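\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\TA}{TA}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Mo}{M^{\circ}}

\begin{document}

\title[Index and total curvature of Bryant surfaces]
{Index and Total Curvature of Bryant Surfaces\\
and Applications to Surfaces of Index One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Morse index of a complete surface of constant mean
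curvature $1$ in hyperbolic space lies between $\TA/(150\pi)$ and
$1+\TA/\pi$, where $\TA$ is its total absolute curvature. Nothing is
assumed about the genus or the ends. In particular the index bounds the
genus and the number of ends linearly. We then study the surfaces of
index one: their genus is at most one, we list those of genus zero, and
we show that the only ones with embedded ends are the embedded catenoid
cousins.
\end{abstract}

\maketitle

\section{Introduction}

A surface in hyperbolic space $\h^3$ whose mean curvature equals one is
called a Bryant surface, after the author of their holomorphic
representation (\cite{bryant}). Locally, such a surface is isometric to
a minimal surface in $\R^3$, its cousin. The two have the same Jacobi
operator $\Delta-2K$, where $K$ is the Gauss curvature.

Fischer-Colbrie (\cite{fc}) proved that a complete oriented minimal
surface in $\R^3$ has finite Morse index exactly when it has finite
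total curvature. She conjectured a quantitative form of this statement,
which Grigor'yan, Netrusov and Yau (\cite{gny}) made explicit: the two
quantities should be comparable, with absolute constants. The upper bound
for the index is due to Tysk (\cite{tysk}) and was improved by Ejiri and
Micallef (\cite{em}). Lower bounds that are linear in the topology were
obtained by Ros (\cite{ros}) and by Chodosh and Maximo
(\cite{cm1}, \cite{cm2}), who derived the conjecture from them. The
minimal surfaces of index one are the catenoid and Enneper's surface, by
a theorem of L\'opez and Ros (\cite{lopezros}).

Less is known in $\h^3$. Da Silveira (\cite{silveira}) showed that
horospheres are the only complete stable Bryant surfaces. Do Carmo and da
Silveira (\cite{cs}) showed that finite index is again equivalent to
finite total curvature. De Lima and Rossman (\cite{lr}) expressed the
index in terms of the secondary Gauss map, computed it for the catenoid
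cousins, and bounded it from below for other examples. The general
eigenvalue estimates of \cite{gny} and \cite{hassannezhad} apply to
Bryant surfaces, but their constants depend on the genus. The genus
estimates of \cite{co} and \cite{ah} for constant mean curvature surfaces
concern compact surfaces, and those of \cite{caniato} involve the area.
To our knowledge it was not known whether the index of a Bryant surface
bounds its genus.

The obstacle is holonomy. The test functions of Ros, Chodosh and Maximo
are inner products of harmonic one-forms with the differentials of the
three Euclidean coordinates. On a Bryant surface these differentials are
those of the cousin, and they are defined only up to a representation of
the fundamental group in $\mathrm{SO}_3$.

Our main result is the hyperbolic version of the conjecture above. Every
complete Bryant surface $M$ satisfies
$$\frac{\TA(M)}{150\pi}\leqslant\Ind(M)\leqslant\frac{\TA(M)}{\pi}+1,$$
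where $\TA(M)$ is the integral of $-K$ (theorem \ref{main}). The ends may
be irregular or non-embedded. The essential point is the lower bound, and
we prove it without constructing test functions. The index is the number
of eigenvalues smaller than $2$ for a spherical metric with cone points.
We put a constant magnetic field of strength at most $5/6$ on this
metric. By the Riemann--Roch theorem, the lowest eigenvalue of the
magnetic Laplacian has a multiplicity proportional to the area. By the
diamagnetic inequality, the heat trace of the ordinary Laplacian is then
large (proposition \ref{lower}). The eigenvalues beyond $2$ are too few
to account for this (proposition \ref{upper}).

In the second part we turn to surfaces of index one. We prove that their
genus is at most one and we list those of genus zero. If the ends are
embedded, we obtain the analogue of the theorem of L\'opez and Ros: the
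surface is an embedded catenoid cousin (theorem \ref{indexone}). The
proof combines the method of Hersch, Yang--Yau and Li--Yau
(\cite{hersch}, \cite{yy}, \cite{ly}) with the balancing of the flux and
with the conformal invariance of the total curvature. We do not decide
whether there is a torus of index one with a non-embedded end.

We end with some consequences of the first theorem. A Bryant surface of
genus $\gamma$ with $n$ ends satisfies $2\gamma+n\leqslant75\Ind(M)+1$
(corollary \ref{topology}). The estimates also hold, with the same
constants, in every hyperbolic $3$-manifold (proposition \ref{quotient}).

\section{Preliminaries and notations} \label{prel}

All surfaces are connected and oriented, and the mean curvature is the
average of the principal curvatures. Let $f:M\to\h^3$ be a complete
conformal immersion of mean curvature one, with induced metric $\rmd s^2$
and area element $\rmd A$. If $\mathring{A}$ is the traceless second
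fundamental form, the Gauss equation reads
$K=-\frac12|\mathring{A}|^2$. We set
$$\TA(M)=\int_M(-K)\,\rmd A=2\pi a.$$
The index $\Ind(M)$ is the supremum of the dimensions of the subspaces of
$C_c^\infty(M)$ on which the quadratic form
$$\varphi\mapsto\int_M\left(|\nabla\varphi|^2+2K\varphi^2\right)\rmd A$$
is negative definite. Imposing a volume constraint would change it by at
most one.

Horospheres have $\TA=\Ind=0$, and $\TA$ and $\Ind$ are simultaneously
infinite (\cite{cs}). So from now on we assume that $0<a<\infty$.

We use the conventions of \cite{ruy2}. We have $f=FF^*$, where $F$ is a
holomorphic map from the universal cover of $M$ to $\mathrm{SL}_2(\C)$
whose monodromy acts on the right by elements of $\mathrm{SU}_2$. Let
$(g,\omega)$ be the Weierstrass data, $Q=\omega\,\rmd g$ the Hopf
differential and $G$ the hyperbolic Gauss map. Both $Q$ and $G$ are
single-valued. Since $M$ is not a horosphere, $Q\not\equiv0$ and $G$ is
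not constant. We have $\rmd s^2=(1+|g|^2)^2|\omega|^2$ and
(\cite{uydual})
\begin{equation} \label{dual}
(\rmd F)F^{-1}=
\begin{pmatrix}G&-G^2\\1&-G\end{pmatrix}\frac{Q}{\rmd G}.
\end{equation}

The pseudometric
$$\rmd\sigma^2=-K\,\rmd s^2=\frac{4|\rmd g|^2}{(1+|g|^2)^2}$$
has curvature $1$ and area $2\pi a$. We write $\rmd A_\sigma$ for its
area element. By Huber's theorem (\cite{huber}), $M$ is a compact Riemann
surface $\Mb$ of genus $\gamma$ with $n$ points $p_1,\dots,p_n$ removed.
Bryant (\cite{bryant}, propositions 4 and 5) proved that $Q$ is
meromorphic on $\Mb$, and that each $p\in\Mb$ has a local coordinate in
which
\begin{equation} \label{cone}
\rmd\sigma^2=\frac{4\beta^2|z|^{2\beta-2}|\rmd z|^2}{(1+|z|^{2\beta})^2},
\qquad\beta=\beta_p>0.
\end{equation}
For $p\in M$ the number $\beta_p$ is the integer $1+\ord_pQ$. The
Gauss--Bonnet formula gives
\begin{equation} \label{gb}
a=2-2\gamma+\sum_{p\in\Mb}(\beta_p-1).
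\end{equation}
Since $Q$ has degree $4\gamma-4$, this can be written as
\begin{equation} \label{nu}
a=2\gamma-2+n+\sum_{j=1}^n\nu_j,\qquad
\nu_j=\beta_{p_j}-\ord_{p_j}Q-2.
\end{equation}
Umehara and Yamada (\cite{uy}, proposition 4.1; see also \cite{ruy2},
section 3) showed that $\nu_j>0$. This is a strict form of the
Cohn-Vossen inequality
\begin{equation} \label{cv}
2\gamma-2+n\leqslant a.
\end{equation}
The end $p_j$ is called regular if $G$ is meromorphic there. This happens
if and only if $\ord_{p_j}Q\geqslant-2$ (\cite{uy}). An end is called
embedded if $f$ is injective on a punctured neighbourhood of it.

Let $\Mo$ be $M$ with its finitely many umbilic points removed. The usual
logarithmic cut-off provides functions
$\chi_\varepsilon\in C_c^\infty(\Mo)$ with values in $[0,1]$ such that
$\chi_\varepsilon\to1$ pointwise on $\Mo$ and
$\int|\nabla\chi_\varepsilon|^2\,\rmd A\to0$ as $\varepsilon\to0$. Recall
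that the Dirichlet integral is conformally invariant.

Let $\Delta_\sigma\geqslant0$ be the Friedrichs extension of the
Laplacian of $(\Mo,\rmd\sigma^2)$. Thanks to the $\chi_\varepsilon$, its
form domain contains the Lipschitz functions on $\Mb$. Let $N(\lambda)$
be the rank of its spectral projection on $[0,\lambda)$. The min-max
principle gives
\begin{equation} \label{indn}
\Ind(M)=N(2),
\end{equation}
as in \cite{lr}. The spectrum is discrete (this also follows from
proposition \ref{upper}), and we denote it by
$0=\lambda_0<\lambda_1\leqslant\lambda_2\leqslant\dots$. Thus
$\Ind(M)\geqslant1$, with equality if and only if $\lambda_1\geqslant2$.
The heat trace is
$$Z(t)=\sum_{j\geqslant0}e^{-t\lambda_j}
=t\int_0^\infty N(\lambda)e^{-t\lambda}\,\rmd\lambda.$$

\section{Spectrum of the spherical metric} \label{spectrum}

In this section we only use (\ref{cone}), (\ref{gb}), (\ref{cv}),
(\ref{indn}), and the fact that at most $n$ of the $\beta_p$ are not
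integers.

\subsection{Upper bound for the number of eigenvalues}

We use the raising and lowering operators of a surface of constant
curvature. They go back to Maass and are the standard tool for computing
Landau levels on closed surfaces (\cite{il}, \cite{fv}). Here the cone
points turn the usual equalities into inequalities. A counting inequality
of the same shape for spheres of curvature at least $1$ is proved in
\cite{lwx}.

In a local coordinate $z=x+iy$ on $\Mo$, write
$\rmd\sigma^2=e^{2u}|\rmd z|^2$. Then
\begin{equation} \label{liouville}
4u_{z\bar z}=-e^{2u}.
\end{equation}
Let $T$ be the holomorphic tangent bundle and let $k\geqslant0$. A
section $\varphi(z)\partial_z^k$ of $T^k$ has the norm
$$\|\varphi\|^2=\int|\varphi|^2e^{2(k+1)u}\,\rmd x\,\rmd y.$$
The formula $D_k\varphi=2e^{-2u}\varphi_{\bar z}$ does not depend on the
coordinate. It defines an operator from sections of $T^k$ to sections of
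$T^{k+1}$, whose formal adjoint is
$$D_k^\dagger\psi=-2\left(\psi_z+2(k+1)u_z\psi\right).$$
Let $\cH_k$ be the space of holomorphic sections of $T^k$ over $\Mo$ with
finite norm, and let $h_k$ be its dimension.

\begin{lemma} \label{dimension}
We have $h_k\leqslant(k+2)a+1$. If $\beta_p\leqslant1$ for every $p$,
then $h_0=1$.
\end{lemma}

\begin{proof}
In the coordinate (\ref{cone}), the weight $e^{2(k+1)u}$ is radial and
comparable to $|z|^{2(k+1)(\beta_p-1)}$. The terms of a Laurent series
are therefore orthogonal, and $z^m$ has finite norm near $p$ if and only
if $-m\leqslant\lceil(k+1)(\beta_p-1)\rceil$. So $\cH_k$ is the space of
holomorphic sections of a line bundle over $\Mb$ of degree
$$\delta_k=k(2-2\gamma)+\sum_p\lceil(k+1)(\beta_p-1)\rceil.$$
Rounding up affects at most $n$ terms. By (\ref{gb}) and (\ref{cv}),
$$\delta_k\leqslant k(2-2\gamma)+(k+1)(a+2\gamma-2)+n
=(k+1)a+2\gamma-2+n\leqslant(k+2)a.$$
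The first claim follows, since $h_k\leqslant\max(\delta_k+1,0)$. If all
the $\beta_p$ lie in $(0,1]$, the elements of $\cH_0$ have no poles, so
they are constant.
\end{proof}

\begin{lemma} \label{commute}
For every smooth section $\psi$ of $T^{k+1}$ with compact support in
$\Mo$,
$$\|D_k^\dagger\psi\|^2=\|D_{k+1}\psi\|^2+2(k+1)\|\psi\|^2.$$
\end{lemma}

\begin{proof}
We compute
\begin{align*}
D_kD_k^\dagger\psi&=-4e^{-2u}\left(\psi_{z\bar z}+2(k+1)u_z\psi_{\bar z}
+2(k+1)u_{z\bar z}\psi\right),\\
D_{k+1}^\dagger D_{k+1}\psi&=-4e^{-2u}\left(\psi_{z\bar z}
+2(k+1)u_z\psi_{\bar z}\right).
\end{align*}
By (\ref{liouville}) the difference is $2(k+1)\psi$. We take the inner
product with $\psi$.
\end{proof}

Let $N_k(\lambda)$ be the supremum of the dimensions of the complex
subspaces of $C_c^\infty(\Mo,T^k)$ whose non-zero elements satisfy
$\|D_k\varphi\|^2<\lambda\|\varphi\|^2$. It is zero for
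$\lambda\leqslant0$. For a compactly supported function $\varphi$, the
number $\|D_0\varphi\|^2=4\int|\varphi_{\bar z}|^2\,\rmd x\,\rmd y$ is
the Dirichlet integral. Hence $N_0=N$.

\begin{lemma} \label{ladder}
For $\lambda>0$ we have
$N_k(\lambda)\leqslant h_k+N_{k+1}\left(\lambda-2(k+1)\right)$.
\end{lemma}

\begin{proof}
Let $V$ be a finite-dimensional space as in the definition of
$N_k(\lambda)$. There is $\lambda'\in(0,\lambda)$ such that
$\|D_k\varphi\|^2\leqslant\lambda'\|\varphi\|^2$ on $V$. Let
$V_0=V\cap\cH_k^\perp$, so that $\dim V_0\geqslant\dim V-h_k$.

An $L^2$ section that is orthogonal to
$D_k^\dagger C_c^\infty(\Mo,T^{k+1})$ is a weak solution of
$\varphi_{\bar z}=0$, so it belongs to $\cH_k$. Consequently $V_0$ lies
in the closure of $D_k^\dagger C_c^\infty(\Mo,T^{k+1})$. Given
$\varepsilon\in(0,1)$, we approximate a basis of $V_0$ and obtain a
linear map $\varphi\mapsto\psi$ from $V_0$ to $C_c^\infty(\Mo,T^{k+1})$
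with
$$\|D_k^\dagger\psi-\varphi\|\leqslant\varepsilon\|\varphi\|.$$
Then
$$(1-\varepsilon)\|\varphi\|^2
\leqslant\re\langle\varphi,D_k^\dagger\psi\rangle
=\re\langle D_k\varphi,\psi\rangle
\leqslant\sqrt{\lambda'}\,\|\varphi\|\,\|\psi\|.$$
So the map is injective. If $\varepsilon$ is small enough and
$\varphi\neq0$, we also get
$$\|D_k^\dagger\psi\|\leqslant(1+\varepsilon)\|\varphi\|
\leqslant\frac{1+\varepsilon}{1-\varepsilon}\sqrt{\lambda'}\,\|\psi\|
<\sqrt{\lambda}\,\|\psi\|.$$
By lemma \ref{commute}, this means that
$\|D_{k+1}\psi\|^2<(\lambda-2(k+1))\|\psi\|^2$. Hence
$\dim V_0\leqslant N_{k+1}(\lambda-2(k+1))$.
\end{proof}

\begin{prop} \label{upper}
For every $\lambda>0$,
\begin{equation} \label{count}
N(\lambda)\leqslant\sum_{k(k+1)<\lambda}h_k.
\end{equation}
In particular $\Ind(M)\leqslant h_0$. Moreover, for every $t>0$,
\begin{equation} \label{traceupper}
Z(t)\leqslant\Ind(M)+(h_0+h_1)e^{-2t}+\sum_{k\geqslant2}h_ke^{-k(k+1)t}.
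\end{equation}
\end{prop}

\begin{proof}
After $k$ applications of lemma \ref{ladder}, the remaining term is
$N_k(\lambda-k(k+1))$. It vanishes as soon as $k(k+1)\geqslant\lambda$,
which proves (\ref{count}). To get (\ref{traceupper}), we use
$N(\lambda)\leqslant\Ind(M)$ on $(0,2]$ and (\ref{count}) on $(2,\infty)$
in the integral formula for $Z(t)$.
\end{proof}

\subsection{Lower bound for the heat trace}

We need the diamagnetic, or Kato--Simon, inequality (see \cite{hsu} for
closed manifolds and \cite{guneysu}, chapter VII, in general). Consider a
Hermitian line bundle with a unitary connection $\nabla$ over an
arbitrary Riemannian manifold, which need not be complete. Let $H$ and
$H_0$ be the Friedrichs extensions of $\nabla^*\nabla$ and of the scalar
Laplacian. Then $|e^{-tH}s|\leqslant e^{-tH_0}|s|$ for every $L^2$
section $s$ and every $t>0$. The heat kernel of $H$ is therefore bounded
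in norm by that of $H_0$. Comparing Hilbert--Schmidt norms at time $t/2$,
we obtain
\begin{equation} \label{kato}
\operatorname{Tr}e^{-tH}\leqslant\operatorname{Tr}e^{-tH_0}.
\end{equation}

\begin{lemma} \label{field}
Let $L$ be a holomorphic line bundle of degree $d$ over $\Mb$, and let
$B=d/a$. Then $L$ has a continuous Hermitian metric that is smooth over
$\Mo$ and whose Chern connection satisfies
\begin{equation} \label{bochner}
\int|\nabla s|^2\,\rmd A_\sigma
=4\int|s_{\bar z}|^2\,\rmd x\,\rmd y+B\int|s|^2\,\rmd A_\sigma
\end{equation}
for all $s\in C_c^\infty(\Mo,L)$.
\end{lemma}

\begin{proof}
If a local holomorphic frame has squared norm $e^{-\kappa}$, the
curvature form of the metric is
$2\kappa_{z\bar z}\,\rmd x\wedge\rmd y$. For a smooth metric its integral
is $2\pi d$, which is also the integral of $B\,\rmd A_\sigma$. By
(\ref{cone}), $\rmd A_\sigma$ has a density in $L^q(\Mb)$ for some $q>1$.
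Solving a Poisson equation on $\Mb$, we find
$w\in W^{2,q}(\Mb)\subset C^0(\Mb)$, smooth on $\Mo$, such that
multiplying a given smooth metric by $e^{-w}$ produces the curvature form
$B\,\rmd A_\sigma$.

In the local frame we have $\nabla_{\bar z}=\partial_{\bar z}$ and
$\nabla_z=\partial_z-\kappa_z$, so
$[\nabla_z,\nabla_{\bar z}]=\kappa_{z\bar z}$. Integration by parts gives
$$\int|\nabla_zs|^2\,\rmd x\,\rmd y
=\int\left(|\nabla_{\bar z}s|^2+\kappa_{z\bar z}|s|^2\right)
\rmd x\,\rmd y.$$
Formula (\ref{bochner}) follows, because
$|\nabla s|^2\rmd A_\sigma
=2(|\nabla_zs|^2+|\nabla_{\bar z}s|^2)\,\rmd x\,\rmd y$.
\end{proof}

\begin{prop} \label{lower}
For every integer $d\geqslant0$ and every $t>0$,
$$Z(t)\geqslant(d-\gamma+1)\,e^{-td/a}.$$
\end{prop}

\begin{proof}
We may assume that $d\geqslant\gamma$. Take $L$ of degree $d$ with the
metric of lemma \ref{field}. Let $H$ be the Friedrichs extension of
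$\nabla^*\nabla$ over $(\Mo,\rmd\sigma^2)$. By (\ref{kato}) its heat
trace is at most $Z(t)$, which is finite by proposition \ref{upper} and
lemma \ref{dimension}. So $H$ has discrete spectrum.

By the Riemann--Roch theorem, the space $E$ of holomorphic sections of
$L$ over $\Mb$ has dimension at least $d-\gamma+1$. These sections are
bounded, since the metric is continuous. For $s\in E$ we have
$(\chi_\varepsilon s)_{\bar z}=(\chi_\varepsilon)_{\bar z}\,s$. Hence
(\ref{bochner}) shows that, as $\varepsilon\to0$,
$$\int|\nabla(\chi_\varepsilon s)|^2\,\rmd A_\sigma
\to B\int|s|^2\,\rmd A_\sigma,\qquad
\int|\chi_\varepsilon s|^2\,\rmd A_\sigma\to\int|s|^2\,\rmd A_\sigma,$$
uniformly on the unit sphere of $E$. By the min-max principle, $H$ has at
least $d-\gamma+1$ eigenvalues in $[0,B]$. We conclude by (\ref{kato}).
\end{proof}

\subsection{Comparison of the index with the total curvature}

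\begin{thm} \label{main}
Every complete Bryant surface $M$ satisfies
$$\frac{\TA(M)}{150\pi}\leqslant\Ind(M)\leqslant\frac{\TA(M)}{\pi}+1.$$
\end{thm}

\begin{proof}
As explained in section \ref{prel}, we may assume that $0<a<\infty$. We
must show that $a/75\leqslant\Ind(M)\leqslant2a+1$. The upper bound
follows from proposition \ref{upper} and lemma \ref{dimension}. The lower
bound is clear if $a\leqslant75$, because $\Ind(M)\geqslant1$. So let
$a>75$.

We apply proposition \ref{lower} with $t=3$ and $d=\lfloor5a/6\rfloor$.
By (\ref{cv}) we have $\gamma-1\leqslant a/2$, so
$d-\gamma+1\geqslant a/3-1$. Since $e^{-5/2}>0.082$, we get
$$Z(3)\geqslant e^{-5/2}\left(\frac a3-1\right)
\geqslant0.0273\,a-0.082.$$
On the other hand, $e^{-6}<0.002479$ and
$\sum_{k\geqslant2}(k+2)e^{-3k(k+1)}<10^{-7}$. Thus (\ref{traceupper})
and lemma \ref{dimension} give
$$Z(3)\leqslant\Ind(M)+(5a+2)e^{-6}+10^{-7}(a+1)
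\leqslant\Ind(M)+0.0124\,a+0.005.$$
Therefore $\Ind(M)\geqslant0.0149\,a-0.087$. This exceeds $a/75$ when
$a>75$.
\end{proof}

\begin{rem}
The choice of $d/a$ is limited on both sides. The Riemann--Roch theorem
and (\ref{cv}) provide many sections only if $d/a>1/2$, and the magnetic
eigenvalue is useful only if $d/a<2$. The proof works because this
interval is not empty. We have not tried to optimize the constants.
\end{rem}

\section{Surfaces of index one}

\subsection{Conformal test functions}

The next lemma is the argument of Hersch (\cite{hersch}), in the form
given by Yang and Yau (\cite{yy}) and Li and Yau (\cite{ly}). We include
the proof since we need the case of equality.

\begin{lemma} \label{hersch}
Let $\phi:\Mb\to\s^m$ be a weakly conformal Lipschitz map, smooth on $M$,
whose fibres have measure zero. Then there is a M\"obius transformation
$\Phi$ of $\s^m$ such that $\psi=\Phi\circ\phi$ satisfies
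$$\lambda_1\TA(M)\leqslant2\Area(\psi).$$
If equality holds, the metric induced by $\psi$ on $\Mo$ is
$\frac{\lambda_1}{2}\rmd\sigma^2$.
\end{lemma}

\begin{proof}
The image of the measure $\rmd A_\sigma$ under $\phi$ has no atoms. By
Hersch's lemma we can choose $\Phi$ so that
$\int\psi\,\rmd A_\sigma=0$ in $\R^{m+1}$. We use the coordinates of
$\psi$ as test functions for $\lambda_1$ and add the resulting
inequalities. This gives the estimate, since $|\psi|=1$ and the Dirichlet
integral of $\psi$ is twice its area. In the case of equality we have
$\Delta_\sigma\psi=\lambda_1\psi$. Together with $|\psi|=1$, this implies
$|\rmd\psi|_\sigma^2=\lambda_1$.
\end{proof}

The surface $\Mb$ carries a non-constant meromorphic function of degree
at most $\lfloor(\gamma+3)/2\rfloor$ (\cite{gh}, chapter 2, section 3).
Applying the lemma to this function, we obtain
\begin{equation} \label{yangyau}
\Ind(M)=1\quad\Longrightarrow\quad
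a\leqslant2\left\lfloor\frac{\gamma+3}{2}\right\rfloor.
\end{equation}

\subsection{Surfaces with one end}

The first step in the proof of the next lemma is the balancing formula of
Rossman, Umehara and Yamada (\cite{ruy1}, corollary 3). Their flux is the
residue of the form (\ref{dual}), up to sign.

\begin{lemma} \label{oneend}
If $n=1$, then the end of $M$ is irregular, and $\nu_1>1$.
\end{lemma}

\begin{proof}
Suppose that the end is regular. After an isometry of $\h^3$ we have
$G=z^m$, with $m\geqslant1$, in a coordinate centred at $p_1$. Write
$Q=q(z)\,\rmd z^2$, where $q$ has at most a double pole. The form
$$\alpha=G\frac{Q}{\rmd G}=\frac{z\,q(z)}{m}\,\rmd z$$
is an entry of (\ref{dual}), so it is holomorphic on $M$. It has at most
a simple pole at $p_1$. By the residue theorem it has no pole at all.

Let $(X,Y)$ be a column of $F$, and set $W=GY$. By (\ref{dual}),
$$\rmd X=(X-W)\alpha,\qquad\rmd W=(X-W)\alpha+mW\frac{\rmd z}{z}.$$
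This linear system has a simple pole at $0$, with residue
$\operatorname{diag}(0,m)$. By the method of Frobenius, every solution is
of the form $U_0(z)+z^mU_1(z)\log z$ with $U_0$ and $U_1$ holomorphic. So
the entries $F_{11}$ and $F_{12}$ are bounded on every sector at $p_1$.

The function $|F_{11}|^2+|F_{12}|^2$ is an entry of $FF^*$. It is thus
single-valued, subharmonic on $M$ and bounded. Hence it is constant, and
so are $F_{11}$ and $F_{12}$. Then $\alpha\equiv0$ by (\ref{dual}), which
is a contradiction.

So the end is irregular. This means that $\ord_{p_1}Q\leqslant-3$, and
(\ref{nu}) gives $\nu_1\geqslant\beta_{p_1}+1>1$.
\end{proof}

\subsection{Surfaces with embedded ends}

An embedded end of finite total curvature is regular, by a theorem of Yu
(\cite{yu}). We use the normal forms of such ends obtained by S\'a Earp
and Toubiana (\cite{toubiana}), as stated by Daniel (\cite{daniel},
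section 4). In a suitable coordinate we have $g=z^\mu$, and one of the
following cases occurs.
\begin{itemize}
\item Catenoidal end: $\mu>0$, $\mu\neq1$,
$\omega=z^{-1-\mu}h\,\rmd z$, and the columns of $F$ are
$z^{(-1-\mu)/2}U$ and $z^{(\mu-1)/2}V$.
\item Horospherical end: $\mu$ is an integer, $\mu\geqslant2$,
$\omega=z^{-2}h\,\rmd z$, and the columns of $F$ are $z^{-1}U$ and $V$.
\end{itemize}
Here the function $h$ and the $\C^2$-valued maps $U$ and $V$ are
holomorphic near $0$, with $h(0)\neq0$ and $U(0)\neq0$. In both cases
$\beta_{p_j}=\mu\neq1$.

Write $f=(x_0,x_1,x_2,x_3)$ in the hyperboloid model, so that
$2x_0=\operatorname{tr}(FF^*)$. The map
$$\phi=\frac{1}{x_0}(1,x_1,x_2,x_3):M\to\s^3$$
is the composition of $f$ with a conformal diffeomorphism from $\h^3$
onto a hemisphere. It induces the metric $x_0^{-2}\rmd s^2$.

\begin{lemma} \label{willmore}
Assume that all the ends of $M$ are embedded. Then $\phi$ extends to a
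Lipschitz map on $\Mb$. For every M\"obius transformation $\Phi$ of
$\s^3$, the immersion $\psi=\Phi\circ\phi$, with mean curvature $H_\psi$
and area element $\rmd A_\psi$, satisfies
$$\int_M(1+H_\psi^2)\,\rmd A_\psi=\TA(M)+4\pi(1-\gamma).$$
\end{lemma}

\begin{proof}
Near an end, write the metric induced by $\phi$ as $e^{2v}|\rmd z|^2$,
and let $r=|z|$. The normal forms give
$$e^v=\frac{2(1+r^{2\mu})|h|}{|U|^2+r^{2\theta}|V|^2},$$
with $\theta=\mu$ at a catenoidal end and $\theta=1$ at a horospherical
end. Hence $v$ is bounded, and $r\,\partial_rv\to0$ uniformly as
$r\to0$. In particular $\phi$ is Lipschitz. Composing with $\Phi$ adds to
$v$ a smooth function of $\phi$, so the same two properties hold for
$\psi$.

Let $K_\psi$ be the Gauss curvature of $\psi$. We apply the Gauss--Bonnet
formula to the complement of small disks around the ends. The total
geodesic curvature of each boundary circle tends to $-2\pi$, so the
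integral of $K_\psi\,\rmd A_\psi$ tends to $2\pi(2-2\gamma)$.

The form $|\mathring{A}|^2\rmd A$ is invariant under conformal changes of
the ambient metric. The Gauss equations in $\s^3$ and in $\h^3$ therefore
give
\begin{equation} \label{gauss}
(1+H_\psi^2)\,\rmd A_\psi=K_\psi\,\rmd A_\psi+\rmd A_\sigma.
\end{equation}
We integrate this identity.
\end{proof}

\begin{prop} \label{embedded}
If $\gamma\geqslant1$ and all the ends of $M$ are embedded, then
$\Ind(M)\geqslant2$.
\end{prop}

\begin{proof}
Suppose that $\lambda_1\geqslant2$, and apply lemma \ref{hersch} to
$\phi$. By lemma \ref{willmore},
$$2\TA(M)\leqslant\lambda_1\TA(M)\leqslant2\Area(\psi)
\leqslant2\int_M(1+H_\psi^2)\,\rmd A_\psi\leqslant2\TA(M).$$
All these inequalities are equalities. So $\lambda_1=2$ and
$H_\psi\equiv0$, and $\psi$ induces the metric $\rmd\sigma^2$. Then
$K_\psi=1$, and (\ref{gauss}) becomes
$\rmd A_\sigma=2\,\rmd A_\sigma$. This is absurd.
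\end{proof}

\subsection{Classification}

Rossman, Umehara and Yamada (\cite{ruy2}, theorem 1.1) proved that a
complete Bryant surface with $0<\TA\leqslant4\pi$ is one of the
following:
\begin{enumerate}
\item[(i)] an Enneper cousin, for which $M=\C$ and $g=z$;
\item[(ii)] an embedded catenoid cousin, for which $M=\C^*$ and
$g=z^\mu$ with $0<\mu<1$;
\item[(iii)] a $\delta$-fold cover of a surface of type (ii), with
$\delta\geqslant2$ and $\delta\mu\leqslant1$;
\item[(iv)] a warped catenoid cousin whose secondary Gauss map $g$ is
injective.
\end{enumerate}

\begin{thm} \label{indexone}
Let $M$ be a complete Bryant surface.
\begin{itemize}
\item If $M$ has index one, then its genus is at most one.
\item If $M$ has genus zero, then it has index one if and only if it is
of type {\rm(i)}, {\rm(ii)}, {\rm(iii)} or {\rm(iv)}.
\item If all the ends of $M$ are embedded, then it has index one if and
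only if it is an embedded catenoid cousin.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Ind(M)=1$, so that $0<a<\infty$. By (\ref{nu}) and (\ref{yangyau}),
$$2\gamma-2+n+\sum_{j=1}^n\nu_j
\leqslant2\left\lfloor\frac{\gamma+3}{2}\right\rfloor,$$
where $n\geqslant1$ and every $\nu_j$ is positive. This is impossible for
$\gamma\geqslant4$. For $\gamma=2$ or $3$ it says that
$n+\sum\nu_j\leqslant2$. Then $n=1$ and $\nu_1\leqslant1$, which
contradicts lemma \ref{oneend}. This proves the first assertion.

If $\gamma=0$ and $\Ind(M)=1$, then (\ref{yangyau}) gives
$\TA(M)\leqslant4\pi$, so $M$ is in the list. Conversely, all the
surfaces in the list have $\beta_p\leqslant1$ for every $p$. They have
index one by lemma \ref{dimension} and proposition \ref{upper}.

Finally, let $M$ have index one and embedded ends. By proposition
\ref{embedded} its genus is zero, so it is in the list. The ends of the
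surfaces (iii) are multiply covered. Those of the surfaces (i) and (iv)
have $\beta_{p_j}=1$, which does not occur for an embedded end. Only type
(ii) remains, and we have seen that it has index one.
\end{proof}

\begin{rem}
Theorem \ref{indexone} leaves one case open, that of tori with at least
one non-embedded end. By (\ref{nu}) and (\ref{yangyau}), such a torus of
index one would have at most three ends and $\TA\leqslant8\pi$. We do not
know whether one exists.
\end{rem}

\section{Geometric applications}

\begin{cor} \label{topology}
Let $M$ be a complete Bryant surface of finite index, with genus $\gamma$
and $n$ ends. Then
$$2\gamma+n\leqslant75\Ind(M)+1.$$
In particular, only finitely many topological types occur among the
complete Bryant surfaces of a given finite index.
\end{cor}

\begin{proof}
The inequality holds for a horosphere. In the other cases, (\ref{nu}) and
theorem \ref{main} give $2\gamma-2+n<a\leqslant75\Ind(M)$, and the two
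extreme terms are integers.
\end{proof}

Section \ref{spectrum} makes no use of $F$ or $G$, so the ambient space
need not be simply connected.

\begin{prop} \label{quotient}
Let $M$ be a complete oriented surface of mean curvature one and finite
total curvature, immersed in a hyperbolic $3$-manifold. Then the
inequalities of theorem \ref{main} hold for $M$. In particular, if $M$ is
closed and has genus $\gamma\geqslant2$, then
$$\frac{2\gamma-2}{75}\leqslant\Ind(M)\leqslant4\gamma-3.$$
\end{prop}

\begin{proof}
The Jacobi operator is again $\Delta-2K$, so the claim is clear if
$K\equiv0$. Otherwise $-K\,\rmd s^2$ is a pseudometric of curvature $1$
with zeros of integer order, since this is a local property. Huber's
theorem and the Cohn-Vossen inequality (\ref{cv}) are intrinsic, and they
hold with $n\geqslant0$. Bryant's proposition 4 applies to any
pseudometric of curvature $1$ and finite area on a punctured disk, so it
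gives (\ref{cone}) at the ends. Then (\ref{gb}) and (\ref{indn}) hold as
before, and section \ref{spectrum} applies unchanged. If $M$ is closed,
we have $a=2\gamma-2$.
\end{proof}

\begin{rem}
The same proof applies to complete two-sided oriented minimal surfaces of
finite total curvature in flat $3$-manifolds. In $\R^3$, the constant in
the lower bound is much worse than the constant $1/(6\pi)$ of \cite{cm2}.
\end{rem}

\begin{ex}
Take $M=\C$, $g=z^d$ and $\omega=\rmd z$. This is a complete Bryant
surface with $\TA=4\pi d$. The eigenvalues of $\Delta_\sigma$ are the
numbers $\ell(\ell+1)$ with $\ell=|m|/d+j$, where $m$ and $j$ are
integers and $j\geqslant0$. So the index is $2d-1$, which equals $h_0$.
Letting $d\to\infty$, we see that the coefficient $1/\pi$ in theorem
\ref{main} cannot be lowered below $1/(2\pi)$. Taking $d=1$, we see that
the coefficient $1/(150\pi)$ cannot be raised above $1/(4\pi)$.
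\end{ex}

\begin{rem}
In genus zero, the best coefficient in the lower bound is exactly
$1/(4\pi)$. Indeed, Karpukhin, Nadirashvili, Penskoi and Polterovich
(\cite{knpp}, theorem 1.2) proved that
$\lambda_k\Area\leqslant8\pi k$ for every metric with conical
singularities on the sphere. Taking $k=\Ind(M)$ gives
$\TA(M)\leqslant4\pi\Ind(M)$. We do not know whether this inequality
holds in every genus.
\end{rem}

\end{document}
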